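\documentclass{amsart}

\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\boldsymbol{\Gamma}}
\newcommand{\hG}{\hat{\boldsymbol{\Gamma}}}
\newcommand{\tG}{\tilde{\boldsymbol{\Gamma}}}
\newcommand{\uprod}{{\textstyle\prod_\omega}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ric}{Ric}

\title{Nilpotent extensions and limits of universal covers}
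\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that simple connectivity passes to pointed Gromov--Hausdorff limits
in the presence of discrete cocompact group actions.

If $M_i$ are closed Riemannian $n$-manifolds with $\Ric_{M_i}\ge-(n-1)$ and
$\diam(M_i)\le D$, then every limit of their universal covers is simply
connected. No volume bound is assumed. This is a case of a theorem on proper
geodesic spaces, which proves two conjectures of Zamora.

We next consider closed aspherical manifolds with $\sec\ge-1$ and bounded
diameter. Every Gromov--Hausdorff limit of such manifolds is the quotient of
a contractible topological manifold by a proper action of a discrete group.

The proofs use approximate groups at large scales to replace the collapsed
part of the deck group by a nilpotent lattice. Hilbert's basis theorem then
shows that finitely many identities control the extension of this lattice
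by the component group of the limit.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

We ask whether a limit of universal covers is again simply connected.

A compact, semilocally simply connected limit of simply connected geodesic
spaces is simply connected; see \cite{SW}. This fails for pointed limits,
since a short loop may be contractible only through a homotopy that goes
very far away. For instance, rescaled Berger spheres converge to
$S^1\times\R^2$. The universal covers that arise in collapsing theory
\cite{FY92,KW} have an additional feature: they carry discrete isometric
actions with quotients of bounded diameter. Zamora conjectured that this
feature restores simple connectivity of the limit, provided that the limit
is semilocally simply connected and its isometry group is a Lie group
\cite[Section~1.3]{Zamora}.

Zamora proved this when the diameters of the quotients tend to zero. Under a
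lower Ricci curvature bound, finite fundamental groups are covered by the
diameter ratio theorem of Kapovitch and Wilking \cite{KW}, which makes the
limit compact. For arbitrary fundamental groups, Wang \cite{Wang2023} showed
that the fundamental group of the limit is generated by loops in the orbits
of a torus, the maximal torus of the limit group. To our knowledge, it has
remained open whether these loops are contractible. Our first result shows
that they are.

\begin{theorem}\label{thm:ricci}
Let $M_i$ be closed Riemannian $n$-manifolds satisfying
\[
\Ric_{M_i}\ge-(n-1),\qquad \diam(M_i)\le D.
\]
Then every pointed Gromov--Hausdorff limit of the universal covers
$\widetilde M_i$ is simply connected. The same holds for compact
$\mathrm{RCD}(K,N)$ spaces of diameter at most $D$.
\end{theorem}

Theorem~\ref{thm:ricci} follows from a statement that involves no curvature.
Call a covering of a metric space \emph{uniform} if, for some $\epsilon>0$,
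all open $\epsilon$-balls are evenly covered. Call a locally compact group
$G$ \emph{pro-Lie} if every neighborhood of the identity contains a compact
normal subgroup $K$ such that $G/K$ is a Lie group.

\begin{thmA}
Let $X_i$ be simply connected proper geodesic spaces, and let
$\Gamma_i\le\Isom(X_i)$ be discrete subgroups with
$\diam(X_i/\Gamma_i)\le D$. Suppose that
\[
(X_i,p_i,\Gamma_i)\xrightarrow{\mathrm{eGH}}(X,p,G)
\]
and that $G$ is pro-Lie. Then every connected uniform covering of $X$ is
trivial. In particular, if $X$ is semilocally simply connected, then it is
simply connected.
\end{thmA}

If $\Isom(X)$ is a Lie group, then so is $G$. Thus Theorem~A proves the
conjecture above.

In the same paper, Zamora conjectured that a limit of simply connected
spaces with $\diam(X_i/\Gamma_i)\to0$ is simply connected, with no
assumption on the limit. Here the difficulty is that the limit might a
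priori contain an infinite-dimensional torus. Our second main result proves
this conjecture in a stronger form.

\begin{thmB}
Let $X_i$ be simply connected proper geodesic spaces, and let
$\Gamma_i\le\Isom(X_i)$ be discrete subgroups with
$\diam(X_i/\Gamma_i)\to0$. Then every proper pointed Gromov--Hausdorff limit
of the $X_i$ is a simply connected nilpotent Lie group with an invariant
metric.
\end{thmB}

We next turn to aspherical manifolds. Fukaya \cite{Fukaya} showed that,
under two-sided bounds on sectional curvature and a bound on diameter, their
limits are aspherical orbifolds. With only a lower sectional curvature
bound, Bru\`e--Naber--Semola \cite{BNS} proved that limits of tori are tori,
and Rong \cite{Rong} proved the corresponding statement for nilmanifolds.
Rong also conjectured that the limit is an aspherical manifold under a
suitable condition on the fundamental group. The following theorem describes
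the limit for every fundamental group.

\begin{thmC}
Let $M_i$ be closed aspherical $n$-manifolds with $\sec_{M_i}\ge-1$ and
$\diam(M_i)\le D$. Suppose that
\[
(\widetilde M_i,\tilde p_i,\pi_1(M_i))\xrightarrow{\mathrm{eGH}}(Y,y,G),
\]
so that $M_i$ converges to $X=Y/G$. Set $k=n-\dim X$ and $\Lambda=G/G_0$.
Then:
\begin{enumerate}
\item $G_0$ is a simply connected nilpotent Lie group of dimension $k$, and
it acts freely on $Y$.
\item $Y$ and $Z=Y/G_0$ are contractible topological manifolds, of
dimensions $n$ and $n-k$.
\item For all large $i$, $\pi_1(M_i)$ has a normal nilpotent subgroup of
rank $k$ with quotient $\Lambda$.
\end{enumerate}
In particular, $X=Z/\Lambda$. If $\Lambda$ is torsion-free, then $X$ is a
closed aspherical topological manifold.
\end{thmC}

\begin{remark}
The manifold conclusion of Theorem~C fails under a lower Ricci curvature
bound, even for tori \cite{Zhou}. Rong's conjecture has a second part, on
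smooth structures under a Reifenberg condition, which we do not address. We
also do not know whether Theorem~A holds when $G$ is not pro-Lie.
\end{remark}

Our method starts from an idea of Wang \cite{Wang2026}. Building on
\cite{BGT,Zamora}, he identifies large bounded subsets of a discrete group
near a nilpotent Lie group with subsets of a nilpotent lattice. He treats a
torus in the limit by lifting to the universal covering group and dividing
by central periods. The resulting abstract groups are then used to build
covering spaces. In \cite{Wang2026} this is done for virtually nilpotent
limit groups. We need it for limit groups whose component group $\Lambda$ is
an arbitrary finitely presented group, and a new obstruction appears.

We sketch the proof of Theorem~A. A nontrivial covering of $X$ gives a
covering of larger and larger balls in $X_i$, and an extension
$\hat\Gamma_i$ of a larger and larger part of $\Gamma_i$. If $\hat\Gamma_i$
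mapped to a genuine group in which the deck transformations survive, then
the covering would extend over $X_i$, which is impossible. The natural
candidate is an extension of $\Lambda$ by $N_i/\Pi_i'$, where $N_i$ is the
nilpotent lattice and $\Pi_i'$ is a group of periods. As in \cite{EM}, the
extension exists exactly when every identity among the relations of
$\Lambda$ takes a trivial value. Each fixed identity does so for large $i$.
However, infinitely many identities may be needed, and the group $N_i$ and
the action on it both depend on $i$.

We resolve this by representing $N_i\rtimes\Aut(N_i)$ by integer matrices of
bounded size. The logarithms of the values of the identities become
polynomials in the matrix entries. By Hilbert's basis theorem, finitely many
identities generate all the values over $\Z$, simultaneously for all $i$.
This is an integral variant of the familiar argument that linear groups are
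equationally Noetherian; see \cite{BMR}.

Section~2 contains the preliminaries, and Section~3 gives examples.
Section~4 constructs the nilpotent lattices, and Section~5 constructs the
extensions. Theorems~A, B and~\ref{thm:ricci} are proved in Section~6, and
Theorem~C in Section~7.

\section{Preliminaries}

\subsection{Defining subsets and covering spaces}\label{sub:covers}
Let $S$ be a subset of a group or of a local group. A map $\psi$ from $S$ to
a group is a \emph{local homomorphism} if $\psi(ab)=\psi(a)\psi(b)$ whenever
$a,b,ab\in S$. The \emph{groupification} of $S$ is the target of the
universal local homomorphism. It has one generator for each element of $S$,
and the relations just listed.

\begin{lemma}[{\cite{Macbeath}, \cite[Theorem~I.8.10]{BH}}]\label{lem:macbeath}
Let a group $\Gamma$ act by homeomorphisms on a simply connected space $Y$.
Let $U\subset Y$ be open and path-connected, with $\Gamma U=Y$. Then every
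local homomorphism on $\{\gamma:\gamma U\cap U\ne\emptyset\}$ extends
uniquely to a homomorphism on $\Gamma$.
\end{lemma}

The action in Lemma~\ref{lem:macbeath} need not be proper.

Let $X$ be a proper geodesic space and let $\epsilon>0$. The
\emph{$\epsilon$-cover} $\hat X\to X$ of \cite{SW} is the largest connected
covering in which all open $\epsilon$-balls are evenly covered. It is
regular, and $\hat X$ is proper and geodesic in the lifted metric. Distinct
points of a fiber are at distance at least $\epsilon$, and every isometry of
$X$ lifts to $\hat X$.

Let $G\le\Isom(X)$ be closed. The lifts of its elements form a closed
subgroup $\hat G\le\Isom(\hat X)$. The projection $\hat G\to G$ is a
\emph{covering homomorphism}: it is continuous, open and surjective, with
discrete kernel. Its kernel is the deck group.

\subsection{Local groups and discrete approximations}\label{sub:local}
We use local groups in the sense of \cite{BGT}. Locally compact groups are
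assumed second countable, and $L_0$ denotes the identity component of $L$.

\begin{defn}
A \emph{discrete approximation} of a locally compact group $G$ is a sequence
of discrete local groups $\Gamma_i$ and maps $\varphi_i:\Gamma_i\to G$ with
$\varphi_i(1)=1$, subject to the following requirement. Given a compact set
$C\subset G$, a neighborhood $V$ of the identity and $m\in\mathbb N$, for
all large $i$:
\begin{enumerate}
\item $\varphi_i^{-1}(C)$ is finite, and all words of length at most $m$ in
its elements and their inverses are well-defined;
\item $C\subset\varphi_i(\Gamma_i)V$;
\item $\varphi_i(ab^{-1})\in\varphi_i(a)\varphi_i(b)^{-1}V$ for all
$a,b\in\varphi_i^{-1}(C)$.
\end{enumerate}
\end{defn}

If $(X_i,p_i,\Gamma_i)\to(X,p,G)$ in the equivariant sense of \cite{FY92}
and the $\Gamma_i$ are discrete, then the group maps of the convergence form
a discrete approximation.

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. ``Almost all $i$''
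refers to $\omega$, and $\uprod Q_i$ is the ultraproduct of groups $Q_i$. We
often use the following principle. If every sequence $a_i\in S_i$ has a
certain property for almost all $i$, then for almost all $i$ every element
of $S_i$ has it.

Given a discrete approximation, let $\bG$ be the set of sequences
$(\gamma_i)$ for which $\varphi_i(\gamma_i)$ stays in a compact set. We
identify sequences that agree for almost all $i$. Then $\bG$ is a group, and
\[
\varphi:\bG\longrightarrow G,\qquad
\varphi\bigl((\gamma_i)\bigr)=\lim_\omega\varphi_i(\gamma_i),
\]
is a surjective homomorphism.

Three operations produce new discrete approximations. In each of them we
restrict the local groups to the preimages of slowly growing compact sets.
\begin{itemize}
\item One may compose with $G\to G/K$, where $K$ is compact and normal. This
does not change $\bG$.
\item One may restrict to the preimage of an open subgroup of $G$.
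\item One may lift along a covering homomorphism $q:\hat G\to G$.
\end{itemize}
For the last operation, set
\[
\hat\Gamma_i=\{(\gamma,a)\in\Gamma_i\times\hat G:q(a)=\varphi_i(\gamma)\},
\qquad \hat\varphi_i(\gamma,a)=a.
\]
The product of $(\gamma,a)$ and $(\gamma',a')$ is $(\gamma\gamma',a'')$,
where $a''$ is the lift of $\varphi_i(\gamma\gamma')$ close to $aa'$.
Inverses are defined in the same way. On a fixed compact set and for large
$i$, this lift exists and is unique, and uniqueness gives associativity. The
resulting group is the fiber product
\[
\hG=\bG\times_G\hat G.
\]
It contains $\ker q$ as the set of pairs $(1,z)$. Over a small neighborhood
of the identity, $\hat\Gamma_i$ and $\Gamma_i$ are canonically identified.

\begin{defn}
A homomorphism $\Phi:\bG\to\uprod Q_i$ is \emph{induced over} a set
$C\subset G$ if there are maps $\Phi_i:\varphi_i^{-1}(C)\to Q_i$ such that
$\Phi((\gamma_i))=(\Phi_i(\gamma_i))$ whenever all
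$\gamma_i\in\varphi_i^{-1}(C)$. It is \emph{internal} if it is induced over
some compact neighborhood of the identity.
\end{defn}

\begin{lemma}\label{lem:internal}
An internal homomorphism is induced over every compact set $C$. The maps
$\Phi_i$ on $\varphi_i^{-1}(C)$ are local homomorphisms for almost all $i$.
\end{lemma}

\begin{proof}
Suppose that $\Phi$ is induced over the neighborhood $W$ by maps $\Phi_i^0$.
Choose finitely many $g_a\in\bG$ such that the interiors of the sets
$\varphi(g_a)W$ cover $C$. For almost all $i$, each
$\gamma\in\varphi_i^{-1}(C)$ satisfies
$g_{a,i}^{-1}\gamma\in\varphi_i^{-1}(W)$ for some $a$. Choose such an $a$
and set $\Phi_i(\gamma)=\Phi(g_a)_i\,\Phi_i^0(g_{a,i}^{-1}\gamma)$. Along
any sequence the index $a$ is constant for almost all $i$, so these maps
induce $\Phi$. The second assertion follows from the principle above,
applied to sequences of triples.
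\end{proof}

In particular, dividing $G$ by a compact normal subgroup does not change
which homomorphisms are internal.

We need the structure theorem for approximate groups of
Breuillard--Green--Tao \cite{BGT}, in the form due to Zamora \cite{Zamora}.
The formulation below is recorded in \cite[Section~2.2]{Wang2026}.

\begin{theorem}[\cite{BGT,Zamora}]\label{thm:BGT}
Let $\varphi_i:\Gamma_i\to L$ be a discrete approximation of a
$k$-dimensional Lie group. Then $L_0$ is nilpotent. Moreover, there are a
neighborhood $W$ of the identity and a compact set $C\subset L$ such that
the following hold for all large $i$.
\begin{enumerate}
\item There is a finite subgroup $H_i\subset\Gamma_i$, with $\varphi_i(H_i)$
converging to the identity, such that $\varphi_i$ induces a discrete
approximation $\bar\varphi_i:\Gamma_i/H_i\to L$.
\item There are $u_{i,1},\dots,u_{i,k}\in\Gamma_i/H_i$ and numbers
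$m_{i,j}$, tending to infinity with $i$, such that the progression
\[
P_i=\{u_{i,1}^{a_1}\cdots u_{i,k}^{a_k}:|a_j|\le m_{i,j}\}
\]
is well-defined and satisfies
$\bar\varphi_i^{-1}(W)\subset P_i\subset\bar\varphi_i^{-1}(C)$.
\item The groupification of $P_i$ is a torsion-free nilpotent group of rank
$k$.
\end{enumerate}
\end{theorem}

Here and below, rank means Hirsch rank.

\subsection{Properties of nilpotent groups}
A connected nilpotent Lie group $L$ has a unique maximal compact subgroup
$T$, which is a central torus. The quotient $L/T$ is simply connected, and
$\pi_1(L)\cong\Z^{\dim T}$. A simply connected nilpotent Lie group is
diffeomorphic to Euclidean space and has no nontrivial compact subgroup.

\begin{lemma}\label{lem:jennings}
For every $k$ there is $d=d(k)$ with the following property. If $N$ is a
finitely generated torsion-free nilpotent group of rank $k$, then there is a
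homomorphism $N\rtimes\Aut(N)\to GL_d(\Z)$ that is injective on $N$ and maps
$N$ to unipotent matrices.
\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal of $\mathbb QN$, and let $R$ be the image
of $\Z N$ in $\mathbb QN/I^{k+1}$. The group $N$ has $k$ generators $u_j$,
and $R$ is spanned by the monomials of degree at most $k$ in the $u_j-1$.
Hence $R$ is free abelian of rank bounded in terms of $k$. The group $N$
acts unipotently on $R$ by left multiplication, and $\Aut(N)$ acts
compatibly. Since $N$ has class at most $k$, Jennings' theorem
\cite{Jennings} gives $N\cap(1+I^{k+1})=\{1\}$, so $N$ acts faithfully.
Adding a trivial summand makes $d$ depend only on $k$.
\end{proof}

\begin{theorem}[Seifert construction, \cite{KLR,LR}]\label{thm:seifert}
Let $A$ be a lattice in a simply connected nilpotent Lie group $\mathcal A$,
and let $1\to A\to\Gamma\to\Lambda\to1$ be an extension. Suppose that the
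discrete group $\Lambda$ acts properly and cocompactly on a connected,
locally contractible, locally compact metric space $Z$. Then $\Gamma$ acts
properly and cocompactly on $\mathcal A\times Z$, in such a way that $A$
acts by left translations and the projection to $Z$ is equivariant.
\end{theorem}

\subsection{Geometry of Alexandrov spaces}\label{sub:alex}
We use the following facts about finite-dimensional Alexandrov spaces.
Geodesics do not branch, a dense open subset is a manifold, and the quotient
by a closed group of isometries is again an Alexandrov space \cite{BGP}. The
isometry group is a Lie group \cite{FY94}. By Perelman's theorem, every
point has a neighborhood homeomorphic to its tangent cone; see \cite{Kap07}.

\begin{theorem}[\cite{Kap02}]\label{thm:kapovitch}
Let $Y$ be an $n$-dimensional limit of complete Riemannian $n$-manifolds
with $\sec\ge-1$. Then all iterated spaces of directions of $Y$ are
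homeomorphic to spheres. In particular, $Y$ is a topological manifold.
\end{theorem}

\section{Examples}

\subsection{Berger spheres}
Let $S^3_i$ be the round sphere of radius $i$. Let $X_i$ be the quotient of
$S^1\times S^3_i$ by the diagonal circle action, which is the Hopf action on
the second factor. Each $X_i$ is a simply connected homogeneous manifold of
nonnegative curvature, and $X_i\to S^1\times\R^2$; see \cite{Zamora}. Taking
$\Gamma_i=\Isom(X_i)$ shows that discreteness is needed in Theorems~A and~B.
Taking $\Gamma_i$ trivial shows that the diameter bound is needed.

\subsection{A relation created by a sphere}
Let $P\to B$ be a principal circle bundle over a closed manifold, with an
invariant metric. Suppose that its Euler class maps $\pi_2(B)$ onto $m\Z$,
where $m>0$. The manifolds $M_i=P/\Z_i$ collapse to $B$, and the identity
component of the limit group is a circle. The fiber of $M_i\to B$ has order
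$im$ in $\pi_1(M_i)$. This relation is not visible over a small ball in $B$.
It arises from a sphere in $B$, that is, from an identity among the
relations of $\Lambda=\pi_1(B)$.

In this example one sphere works for all $i$. For a general sequence, the
circle is replaced by a nilpotent group on which the monodromy varies with
$i$. Moreover, $\pi_2(B)$ need not be finitely generated over $\Z\Lambda$,
as the group of Stallings \cite{Stallings} shows. So it is not evident that
spheres of bounded size suffice. Lemma~\ref{lem:noether} shows that they do.

\subsection{Klein bottles}
Flat Klein bottles can collapse to an interval. In the notation of
Theorem~C, we then have $Y=\R^2$ and $Z=\R$, and $\Lambda$ is the infinite
dihedral group. Thus $X$ need not be a closed manifold when $\Lambda$ has
torsion.

\section{Nilpotent lattices at large scales}

In this section, $\varphi_i:\Gamma_i\to L$ is a discrete approximation of a
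connected Lie group $L$. By Theorem~\ref{thm:BGT}, $L$ is nilpotent. Let $T$
be its maximal torus, and set $k=\dim L$ and $s=\dim T$. The two statements
below are versions of the constructions in
\cite[Section~5 and Appendix~A]{Wang2026}. We deduce them directly from
Theorem~\ref{thm:BGT}.

\subsection{Construction of the lattices}

\begin{proposition}\label{prop:lattice}
There are torsion-free nilpotent groups $N_i$ of rank $k-s$ and an internal
homomorphism $\iota:\bG\to\uprod N_i$ with the following properties.
\begin{enumerate}
\item There are $u_1,\dots,u_{k-s}\in\bG$ such that the components
$\iota(u_j)_i$ generate $N_i$ for almost all $i$.
\item If $\Psi:\bG\to\uprod Q_i$ is internal and the groups $Q_i$ are
torsion-free, then $\Psi=(\psi_i)\circ\iota$ for some homomorphisms
$\psi_i:N_i\to Q_i$. These are unique for almost all $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
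Composing with $L\to L/T$, we may assume that $L$ is simply connected and
$s=0$. Apply Theorem~\ref{thm:BGT}, and let $N_i$ be the groupification of
$P_i$. Choose a connected open neighborhood $U$ of the identity such that
$UU^{-1}$ has compact closure in the interior of $W$. The canonical maps
$P_i\to N_i$ define a local homomorphism
\[
\varphi^{-1}(UU^{-1})\longrightarrow\uprod N_i .
\]
The group $\bG$ acts transitively on $L$ through $\varphi$. By
Lemma~\ref{lem:macbeath}, this local homomorphism extends to a homomorphism
$\iota$ on $\bG$, which is internal by construction.

Let $u_j\in\bG$ be represented by lifts of the $u_{i,j}$. Since
$m_{i,j}\to\infty$, all powers of $\varphi(u_j)$ lie in the compact set $C$.
Hence $\varphi(u_j)=1$, and $\iota(u_j)_i$ is the image of $u_{i,j}$ in
$N_i$. These images generate $N_i$, which proves (1).

For (2), Lemma~\ref{lem:internal} gives local homomorphisms $\Psi_i$ over a
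large compact set. They are trivial on the finite groups $H_i$, since $Q_i$
is torsion-free. They therefore descend to local homomorphisms on $P_i$, and
these extend to homomorphisms $\psi_i:N_i\to Q_i$. The homomorphisms $\Psi$
and $(\psi_i)\circ\iota$ agree on $\varphi^{-1}(UU^{-1})$, which generates
$\bG$. Uniqueness follows from (1).
\end{proof}

\subsection{Central periods}
Let $\tilde L\to L$ be the universal covering group. Its kernel
$\Pi\cong\Z^s$ is a central subgroup of $\tG=\bG\times_L\tilde L$, and
$\tG/\Pi=\bG$. Proposition~\ref{prop:lattice}, applied to the lifted
approximation of $\tilde L$, gives groups $\tilde N_i$ of rank $k$ and an
internal homomorphism
\[
\tilde\iota:\tG\longrightarrow\uprod\tilde N_i .
\]
Fix a basis $d_1,\dots,d_s$ of $\Pi$. By
Proposition~\ref{prop:lattice}(1), the components $\tilde\iota(d_j)_i$ are
central in $\tilde N_i$ for almost all $i$. They define homomorphisms
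$\Pi\to\tilde N_i$, whose images we denote by $\Pi_i$.

\begin{lemma}\label{lem:periods}
For almost all $i$, the map $\Pi\to\Pi_i$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $Q_i$ be the quotient of $\tilde N_i/\Pi_i$ by its torsion subgroup.
Then $\tilde\iota$ induces an internal homomorphism $\bG\to\uprod Q_i$. By
Proposition~\ref{prop:lattice}(2) for $L$, it factors through homomorphisms
$\psi_i:N_i\to Q_i$, where $\rank N_i=k-s$. By
Proposition~\ref{prop:lattice}(1) for $\tilde L$, the maps $\psi_i$ are
surjective for almost all $i$. Thus
\[
k-\rank\Pi_i=\rank Q_i\le k-s .
\]
So $\Pi_i$ is a quotient of $\Z^s$ of rank at least $s$.
\end{proof}

\section{Construction of the extensions}

\subsection{Finitely many identities}
The point of the next lemma is that the finite set $\Sigma_0$ depends
neither on $N$ nor on $\theta$.

\begin{lemma}\label{lem:noether}
Let $\mathcal F$ be a finitely generated free group, let
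$\Sigma\subset\mathcal F$ be any subset, and let $k\ge0$. There is a finite
set $\Sigma_0\subset\Sigma$ with the following property. Let $N$ be a
finitely generated torsion-free nilpotent group of rank $k$, and let
$\theta:\mathcal F\to N\rtimes\Aut(N)$ be a homomorphism that maps $\Sigma$
into the center of $N$. Then $\theta(\Sigma)$ lies in the subgroup generated
by $\theta(\Sigma_0)$.
\end{lemma}

\begin{proof}
Let $d=d(k)$ be given by Lemma~\ref{lem:jennings}. Assign a $d\times d$
matrix of indeterminates to each free generator of $\mathcal F$. Let
$\mathcal O$ be the ring generated over $\Z$ by these indeterminates and the
inverses of the determinants. It is Noetherian. We obtain a homomorphism
$\rho:\mathcal F\to GL_d(\mathcal O)$. Every homomorphism
$\mathcal F\to GL_d(\Z)$ is the specialization of $\rho$ under a ring
homomorphism $\mathcal O\to\Z$.

For $\sigma\in\Sigma$, define
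\[
\ell(\sigma)=\sum_{m=1}^{d}(-1)^{m-1}\frac{d!}{m}\,(\rho(\sigma)-I)^m
\in M_d(\mathcal O).
\]
The $\mathcal O$-submodule generated by $\ell(\Sigma)$ is generated by
finitely many of these elements, say $\ell(\sigma_1),\dots,\ell(\sigma_r)$.
Set $\Sigma_0=\{\sigma_1,\dots,\sigma_r\}$.

Given $N$ and $\theta$, compose $\theta$ with the representation of
Lemma~\ref{lem:jennings}, and let $\theta'$ be the result. The matrices
$\theta'(\sigma)$, $\sigma\in\Sigma$, are unipotent and commute with each
other. The corresponding specialization takes $\ell(\sigma)$ to
$d!\log\theta'(\sigma)$, and it takes every coefficient in $\mathcal O$ to
an integer. Hence, for each $\sigma\in\Sigma$, there are $c_j\in\Z$ with
\[
\log\theta'(\sigma)=\sum_{j=1}^r c_j\log\theta'(\sigma_j).
\]
Exponentiating gives $\theta'(\sigma)=\prod_j\theta'(\sigma_j)^{c_j}$. The
representation is injective on $N$, so the same equality holds for $\theta$.
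\end{proof}

\subsection{Extension by the component group}

\begin{theorem}\label{thm:extension}
Let $\varphi_i:\Gamma_i\to L$ be a discrete approximation of a Lie group,
and assume that $\Lambda=L/L_0$ is finitely presented. Let $\hat L\to L$ be
a covering homomorphism whose kernel $\Delta$ is contained in $\hat L_0$.
Then there are groups $\mathcal P_i$ and an internal homomorphism
\[
\Phi:\hG=\bG\times_L\hat L\longrightarrow\uprod\mathcal P_i
\]
that is injective on $\Delta$.
\end{theorem}

We prove this in the rest of the section. Since $\Delta\subset\hat L_0$, we
have $\hat L/\hat L_0=\Lambda$. Let $\tilde L$ be the common universal
covering group of $L_0$ and $\hat L_0$, and set
\[
\Pi=\ker(\tilde L\to L_0),\qquad \Pi'=\ker(\tilde L\to\hat L_0).
\]
Then $\Delta=\Pi/\Pi'$. Put $\bG_0=\varphi^{-1}(L_0)$ and
$\tG=\bG_0\times_{L_0}\tilde L$. We have an exact sequence
\begin{equation}\label{eq:exact}
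1\longrightarrow\tG/\Pi'\longrightarrow\hG\longrightarrow\Lambda
\longrightarrow1 .
\end{equation}
Section~4, applied to the approximation of $L_0$, gives groups $\tilde N_i$
of rank $k=\dim L$, the homomorphism $\tilde\iota$, and isomorphisms
$\Pi\to\Pi_i$. Let $\Pi_i'\le\Pi_i$ be the image of $\Pi'$.

Conjugation by an element of $\hat L$ lifts uniquely to an automorphism of
$\tilde L$. Together with conjugation on $\bG_0$, this defines an action
$g\mapsto c_g$ of $\hG$ on $\tG$ that preserves $\Pi'$. If $g$ is the image
of $v\in\tG$, then $c_g$ is conjugation by $v$.

Near the identity, $c_g$ is given by conjugation in the local groups
$\Gamma_i$. Hence $\tilde\iota\circ c_g$ is internal. By
Proposition~\ref{prop:lattice}(2), there are endomorphisms $\alpha_{g,i}$ of
$\tilde N_i$ with
\[
\tilde\iota\circ c_g=(\alpha_{g,i})\circ\tilde\iota .
\]
Uniqueness shows that $g\mapsto(\alpha_{g,i})$ is a homomorphism
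$\hG\to\uprod\Aut(\tilde N_i)$.

Write $\Lambda=\langle x_1,\dots,x_a\mid r_1,\dots,r_b\rangle$, and let $F$
be the free group on $x_1,\dots,x_a$. Choose a homomorphism $\tau:F\to\hG$
lifting $F\to\Lambda$. By \eqref{eq:exact}, each $\tau(r_j)$ is the image of
some $v_j\in\tG$. Let $F$ act on $\tG$ through $\tau$, and set
\[
\mathbf E=\tG\rtimes F,\qquad y_j=v_j^{-1}r_j\in\mathbf E .
\]
Each $y_j$ centralizes $\tG$. There is a natural surjection
$\Theta:\mathbf E\to\hG$. By \eqref{eq:exact}, its kernel is normally
generated by $\Pi'$ and the $y_j$, and $\ker\Theta\cap\tG=\Pi'$.

We now repeat this construction with the lattices. Let $x_l$ act on
$\tilde N_i$ by $\alpha_{\tau(x_l),i}$, and set
\[
E_i=\tilde N_i\rtimes F,\qquad y_{j,i}=\tilde\iota(v_j)_i^{-1}r_j\in E_i .
\]
Then $\tilde\iota$ extends to a homomorphism $\mathbf E\to\uprod E_i$ taking
$y_j$ to $(y_{j,i})$. For almost all $i$, the elements $y_{j,i}$ centralize
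$\tilde N_i$, and $\Pi_i'$ is normal in $E_i$. Indeed, by
Proposition~\ref{prop:lattice}(1), each of these statements amounts to
finitely many equations that hold in $\mathbf E$. Let $J_i$ be the normal
closure of $y_{1,i},\dots,y_{b,i}$ in $E_i$.

\begin{lemma}\label{lem:identities}
For almost all $i$, we have $J_i\cap\tilde N_i\subset\Pi_i'$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the free group on $x_1,\dots,x_a$ and new letters
$t_1,\dots,t_b$. Let $\mathcal J$ be the normal closure of the $t_j$ in
$\mathcal F$. Define homomorphisms
\[
\theta:\mathcal F\to\mathbf E,\qquad \theta_i:\mathcal F\to E_i,\qquad
q:\mathcal F\to F
\]
that fix each $x_l$ and send $t_j$ to $y_j$, $y_{j,i}$ and $r_j$,
respectively. Composing $\theta$ or $\theta_i$ with the projection to $F$
gives $q$. Set
\[
\Sigma=\mathcal J\cap\ker q .
\]
This is the set of identities among the relations. It does not depend on
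$i$.

The subgroup $\theta_i(\mathcal J)$ centralizes $\tilde N_i$ and is
normalized by $F$. It is therefore normal in $E_i$, and so it equals $J_i$.
Consequently,
\[
J_i\cap\tilde N_i=\theta_i(\Sigma),
\]
and this group is central in $\tilde N_i$. Apply Lemma~\ref{lem:noether} to
the compositions of $\theta_i$ with
$E_i\to\tilde N_i\rtimes\Aut(\tilde N_i)$. We obtain one finite set
$\Sigma_0\subset\Sigma$ such that $\theta_i(\Sigma_0)$ generates
$\theta_i(\Sigma)$ for almost all $i$.

For each $\sigma\in\Sigma_0$, we have
$\theta(\sigma)\in\ker\Theta\cap\tG=\Pi'$. Hence $\theta_i(\sigma)\in\Pi_i'$
for almost all $i$. Since $\Sigma_0$ is finite, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
Set $\mathcal P_i=E_i/\Pi_i'J_i$. The homomorphism
$\mathbf E\to\uprod\mathcal P_i$ kills $\Pi'$ and the $y_j$, so it descends
to a homomorphism $\Phi$ on $\hG$. Near the identity $\Phi$ is given by
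$\tilde\iota$, so it is internal. By Lemma~\ref{lem:identities},
$\tilde N_i/\Pi_i'$ embeds in $\mathcal P_i$ for almost all $i$. By
Lemma~\ref{lem:periods}, $\Delta=\Pi/\Pi'$ maps isomorphically onto its
subgroup $\Pi_i/\Pi_i'$. Thus $\Phi$ is injective on $\Delta$.
\end{proof}

\section{Limits of simply connected spaces}

Throughout this section, $X_i$ and $\Gamma_i$ are as in Theorem~A, and
$(X_i,p_i,\Gamma_i)\to(X,p,G)$. Let $f_i$ and $\varphi_i$ be the
approximating maps on spaces and on groups, with $f_i(p_i)=p$.

\subsection{The component group}
The following lemma is essentially contained in \cite{FY92,Wang2023}.

\begin{lemma}\label{lem:fp}
Let $K$ be a compact normal subgroup of $G$ such that $L=G/K$ is a Lie
group. Then $\Lambda=L/L_0$ is finitely presented. Moreover, for large $i$
there are homomorphisms $\lambda_i:\Gamma_i\to\Lambda$ such that, for every
$\gamma=(\gamma_i)\in\bG$, the image of $\varphi(\gamma)$ in $\Lambda$
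equals $\lambda_i(\gamma_i)$ for almost all $i$.
\end{lemma}

\begin{proof}
After enlarging $D$, we may assume that $K$ moves $p$ by less than $D$. Let
$S\subset\Lambda$ be the finite image of $\{g\in G:d(gp,p)\le5D\}$. Its
groupification $\Lambda'$ is finitely presented. Set
$S_i=\{\gamma\in\Gamma_i:d(\gamma p_i,p_i)<4D\}$. For large $i$, taking the
class of $\varphi_i(\gamma)$ in $\Lambda$ defines a local homomorphism
$S_i\to S$. By Lemma~\ref{lem:macbeath} with $U=B_{2D}(p_i)$, it extends to
a homomorphism $\lambda_i':\Gamma_i\to\Lambda'$.

For $(\gamma_i)\in\bG$, each $\gamma_i$ is a product of a bounded number of
elements of $S_i$. Thus $\lambda_i'(\gamma_i)$ is constant for almost all
$i$, and we obtain a homomorphism $\bG\to\Lambda'$. It kills the preimage of
a small neighborhood of the identity in $L$, hence the preimage of $L_0$. So
it descends to a homomorphism $\Lambda\to\Lambda'$, which is a section of
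the natural map $\Lambda'\to\Lambda$. A retract of a finitely presented
group is finitely presented. Finally, let $\lambda_i$ be the composition of
$\lambda_i'$ with $\Lambda'\to\Lambda$.
\end{proof}

\subsection{Holonomy along loops}
Fix $\epsilon>0$. Let $\hat X$ be the $\epsilon$-cover of $X$, with deck
group $\Delta$ and base point $\hat p$ over $p$. Let $\hat G$ be the group
of lifts of $G$, and let $\hat\Gamma_i$ and $\hG=\bG\times_G\hat G$ be as in
Section~\ref{sub:local}. Set $\eta=\epsilon/10$.

\begin{lemma}\label{lem:holonomy}
Every internal homomorphism $\Phi:\hG\to\uprod\mathcal P_i$ is trivial on
$\Delta$.
\end{lemma}

\begin{proof}
Let $i$ be large. For each $x\in X_i$, choose $c(x)\in\Gamma_i$ with
$d(c(x)^{-1}x,p_i)\le D$. Choose also a point $\hat y(x)\in B_{D+1}(\hat p)$
over $f_i(c(x)^{-1}x)$. We take $c(p_i)=1$ and $\hat y(p_i)=\hat p$.

Suppose that $d(x,x')<\eta$, and put $\gamma=c(x)^{-1}c(x')$. The
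displacement of $p_i$ under $\gamma$ is at most $2D+\eta$. By equivariant
convergence, $\varphi_i(\gamma)$ takes $f_i(c(x')^{-1}x')$ to within $2\eta$
of $f_i(c(x)^{-1}x)$. So there is a unique lift $a\in\hat G$ of
$\varphi_i(\gamma)$ such that
\[
d\bigl(a\hat y(x'),\hat y(x)\bigr)<2\eta .
\]
Define $t(x,x')=(\gamma,a)\in\hat\Gamma_i$. All these elements lie over a
compact subset of $\hat G$ that does not depend on $i$.

If $x,x',x''$ are pairwise closer than $\eta$, then
\begin{equation}\label{eq:cocycle}
t(x,x')\,t(x',x'')=t(x,x'').
\end{equation}
Indeed, the first components agree. The second components are therefore
lifts of the same isometry. For large $i$, both take $\hat y(x'')$ to within
$5\eta$ of $\hat y(x)$. Since distinct points of a fiber are at distance at
least $10\eta$, the two lifts coincide.

Let $\Phi_i$ be the local homomorphisms given by Lemma~\ref{lem:internal}
over this compact set. Let $x^0,\dots,x^m=x^0$ be a closed chain in $X_i$
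with steps shorter than $\eta$. We claim that, for almost all $i$,
\begin{equation}\label{eq:trivial}
\Phi_i\bigl(t(x^0,x^1)\bigr)\cdots\Phi_i\bigl(t(x^{m-1},x^m)\bigr)=1 .
\end{equation}
Join consecutive points by shortest geodesics. The resulting loop bounds a
disc, because $X_i$ is simply connected. Triangulate the disc so that the
image of each triangle has diameter less than $\eta$. By \eqref{eq:cocycle},
neither subdividing the geodesics nor removing a triangle changes whether
the product is trivial. This proves \eqref{eq:trivial}.

Now let $z\in\Delta$. Choose a chain
$\hat p=\hat x^0,\dots,\hat x^m=z\hat p$ in $\hat X$ with steps shorter than
$\eta$, and let $x^j\in X$ be the image of $\hat x^j$. Choose $x_i^j\in X_i$
converging to $x^j$, with $x_i^0=x_i^m=p_i$. The elements
$t(x_i^{j-1},x_i^j)$ define $t^j\in\hG$. Write
\[
t^1\cdots t^j=(c^j,a^j),\qquad
\hat y^j=\lim_\omega\hat y(x_i^j).
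\]
Then $c^j=(c(x_i^j))$, so $a^j\hat y^j$ lies over $x^j$. Moreover,
$d(a^j\hat y^j,a^{j-1}\hat y^{j-1})\le2\eta$. By induction,
$a^j\hat y^j=\hat x^j$ for all $j$. For $j=m$, we have $c^m=1$ and
$\hat y^m=\hat p$. Hence $t^1\cdots t^m=(1,z)$, and \eqref{eq:trivial} gives
$\Phi(1,z)=1$.
\end{proof}

\subsection{Proofs of Theorems A and B}

\begin{proof}[Proof of Theorem A]
For the first assertion, it suffices to show that $\Delta$ is trivial for
every $\epsilon>0$. Choose a compact normal subgroup $K\le G$ such that
$L=G/K$ is a Lie group and $K$ moves the points of $B_{D+1}(p)$ by less than
$\eta$. By normality and cocompactness, $K$ moves every point of $X$ by less
than $\eta$. Hence each element of $K$ has a unique lift that moves every
point of $\hat X$ by less than $\eta$. These lifts form a compact normal
subgroup $\hat K\le\hat G$ that meets $\Delta$ trivially. Thus
$\hat L=\hat G/\hat K\to L$ is a covering homomorphism with kernel $\Delta$,
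and
\[
\hG=\bG\times_G\hat G=\bG\times_L\hat L .
\]

The natural homomorphism $\hG\to\hat L/\hat L_0$ is trivial near the
identity. It is therefore internal as a map to the ultrapower of
$\hat L/\hat L_0$. Lemma~\ref{lem:holonomy} gives $\Delta\subset\hat L_0$.
This step recovers the reduction to torus orbits in \cite{Wang2023}.

By Lemma~\ref{lem:fp}, $L/L_0$ is finitely presented. So
Theorem~\ref{thm:extension} gives an internal homomorphism that is injective
on $\Delta$. By Lemma~\ref{lem:holonomy}, it is also trivial on $\Delta$.
Hence $\Delta$ is trivial.

Suppose now that $X$ is semilocally simply connected. Since $X/G$ is
compact, there is $\epsilon>0$ such that every loop in an $\epsilon$-ball is
contractible in $X$. The universal cover of $X$ is then uniform, and so it
is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ricci}]
The universal covers are simply connected $\mathrm{RCD}(K,N)$ spaces
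\cite{MW,WangRCD}. After passing to a subsequence, the deck groups and the
normalized measures converge as well. The limit is an $\mathrm{RCD}(K,N)$
space. Its isometry group is a Lie group \cite{GS,Sosa}, and it is
semilocally simply connected \cite{WangRCD}. Theorem~A applies.
\end{proof}

\begin{proof}[Proof of Theorem B]
Pass to a subsequence with $(X_i,p_i,\Gamma_i)\to(X,p,G)$. Then $G$ acts
transitively on $X$. An open subgroup of $G$ has open orbits, so it is also
transitive. Since the stabilizer of $p$ is compact, every open subgroup has
finite index. It follows that $G/G_0$ is compact, and so $G$ is pro-Lie by
the Gleason--Yamabe theorem \cite{MZ}. By Theorem~A, every connected uniform
covering of $X$ is trivial.

By the main theorem of \cite{Zamora}, $X$ is a nilpotent locally compact
group with an invariant metric. It is connected, hence pro-Lie. Let $K\le X$
be a compact normal subgroup such that $X/K$ is a Lie group, and let
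$\tilde L$ be the universal covering group of $X/K$. The covering
$X\times_{X/K}\tilde L\to X$ is uniform, because the metric is invariant.
Its identity component therefore maps isomorphically onto $X$. Thus
$X\to X/K$ lifts to a continuous homomorphism $X\to\tilde L$. This lift
kills $K$, since $\tilde L$ has no nontrivial compact subgroup. So
$\tilde L\to X/K$ has a section, and $X/K$ is simply connected.

Let $K'$ be another such subgroup. The image of $K$ in the simply connected
nilpotent Lie group $X/K'$ is compact, hence trivial. Therefore
$K\subset K'$. As $K'$ can be chosen arbitrarily small, $K$ is trivial.
\end{proof}

\section{Limits of aspherical manifolds}

We keep the notation of Theorem~C and write $\Gamma_i=\pi_1(M_i)$. These
groups are torsion-free. Both $Y$ and $Z=Y/G_0$ are Alexandrov spaces, $G$
is a Lie group, and $\Lambda$ acts properly and cocompactly on $Z$. By
Theorem~\ref{thm:BGT}, $G_0$ is nilpotent. Let $T$ be its maximal torus, and
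set $l=\dim G_0$ and $s=\dim T$.

\subsection{The Seifert model}
Let $\lambda_i:\Gamma_i\to\Lambda$ be the homomorphisms of
Lemma~\ref{lem:fp}, with $K$ trivial.

\begin{lemma}\label{lem:kernel}
For almost all $i$, $\lambda_i$ is surjective, and its kernel $A_i$ is a
finitely generated nilpotent group of rank at most $l-s$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:lattice} to $\bG_0=\varphi^{-1}(G_0)$ and to the
inclusion $\bG_0\to\uprod\Gamma_i$. We obtain homomorphisms
$\psi_i:N_i\to\Gamma_i$. Their images $A_i'$ are nilpotent of rank at most
$l-s$, and they are generated by the components of finitely many elements of
$\bG_0$. Moreover, $\bG_0\subset\uprod A_i'$.

Take a finite presentation $F\to\Lambda$ and lift it to $\tau:F\to\bG$, with
components $\tau_i:F\to\Gamma_i$. We have $\bG=\bG_0\,\tau(F)$, and
$\Gamma_i$ is generated by the elements that move $\tilde p_i$ by less than
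$4D$. Hence $A_i'$ and $\tau_i(F)$ generate $\Gamma_i$ for almost all $i$.
The following also hold for almost all $i$, since each involves only
finitely many elements of $\bG$:
\begin{itemize}
\item $\tau_i(F)$ normalizes $A_i'$, and $\tau_i$ maps the relators into
$A_i'$;
\item $\lambda_i$ kills $A_i'$, and $\lambda_i\circ\tau_i$ is the given map
$F\to\Lambda$.
\end{itemize}
Thus $\tau_i$ induces a surjection $\Lambda\to\Gamma_i/A_i'$ whose
composition with $\lambda_i$ is the identity. It follows that $A_i=A_i'$.
\end{proof}

\begin{lemma}\label{lem:dim}
We have $\dim Z=\dim Y-l$.
\end{lemma}

\begin{proof}
Every isotropy group of $G_0$ lies in $T$, which has countably many closed
subgroups. Since geodesics do not branch, the fixed set of a nontrivial
isometry is nowhere dense. By Baire's theorem, some point has trivial
isotropy. By the slice theorem \cite{Palais}, it has a neighborhood
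homeomorphic to the product of $\R^l$ with an open subset of $Z$.
\end{proof}

Let $\mathcal A_i$ be the Malcev completion of the torsion-free nilpotent
group $A_i$. By Theorem~\ref{thm:seifert}, $\Gamma_i$ acts properly and
cocompactly on
\[
W_i=\mathcal A_i\times Z .
\]
The action is free because $\Gamma_i$ is torsion-free.

\begin{lemma}\label{lem:maps}
For almost all $i$, there are continuous $\Gamma_i$-equivariant maps
$u:\widetilde M_i\to W_i$ and $v:W_i\to\widetilde M_i$ such that $v\circ u$
is equivariantly homotopic to the identity.
\end{lemma}

\begin{proof}
Triangulate $M_i$ with mesh less than $1/i$, and lift the triangulation to
$\widetilde M_i$. Choose a representative $w\in B_{D+1}(\tilde p_i)$ in each
orbit of vertices. Define $h(\gamma w)=\lambda_i(\gamma)\bar f_i(w)$, where
$\bar f_i$ is the approximating map followed by the projection $Y\to Z$. By
equivariant convergence, the images of adjacent vertices are at distance at
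most $\epsilon_i$, where $\lim_\omega\epsilon_i=0$.

The space $Z$ is locally contractible, and uniformly so by cocompactness.
Since $\Gamma_i$ acts freely on $\widetilde M_i$, we can extend $h$ over the
skeleta, one orbit of simplices at a time. This gives a continuous
equivariant map $h:\widetilde M_i\to Z$.

The pullback of $W_i\to Z$ under $h$ descends to a fiber bundle over $M_i$
with contractible fiber $\mathcal A_i$. A section of this bundle gives $u$.
Since $\widetilde M_i$ is contractible, the covering $W_i\to W_i/\Gamma_i$
is classified by a map to $M_i$, which gives $v$. For the same reason, any
two equivariant self-maps of $\widetilde M_i$ are equivariantly homotopic.
\end{proof}

\subsection{Equivariant tangent cones}
The next lemma is an Alexandrov counterpart of
\cite[Section~6.1]{Wang2026}.

\begin{lemma}\label{lem:cone}
Suppose that $G_0$ acts freely on $Y$. If $x\in Y$ has image $z\in Z$, then
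$T_xY$ is isometric to $\R^l\times T_zZ$.
\end{lemma}

\begin{proof}
Choose $\mu_j\to\infty$ such that $(\mu_jY,x,G_0)\to(T_xY,o,H)$. Then
$T_zZ=T_xY/H$. Let $q$ be an interior point of a shortest geodesic that
leaves $x$ in a direction $\xi$. We claim that, for any $q_j\to q$, the
functions
\begin{equation}\label{eq:busemann}
\mu_j\bigl(d(q_j,\cdot)-d(q_j,x)\bigr)
\end{equation}
converge to the function $-\langle\xi,\cdot\rangle$ on $T_xY$.

Let $c$ be a shortest geodesic leaving $x$ in a direction $\zeta$. The
functions $t\mapsto d(q_j,c(t))$ are uniformly semiconcave near $0$, and
they converge uniformly to $d(q,c(t))$. The geodesic from $x$ to $q$ is
unique, so the directions from $x$ to $q_j$ converge to $\xi$. By the first
variation formula, the derivatives at $0$ converge to
$-\cos\angle(\xi,\zeta)$, which is the derivative of the limit function. By
semiconcavity, the difference quotients at any times $t_j\to0$ have the same
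limit. The claim follows, since geodesic directions are dense and the
functions \eqref{eq:busemann} are $1$-Lipschitz on $\mu_jY$.

Let $h\in H$ be the limit of $g_j\in G_0$. Then $g_jx\to x$, so $g_j\to1$
because the action is free and proper. Apply the claim with $q_j=q$ and with
$q_j=g_j^{-1}q$. We find that $\langle\xi,hw\rangle-\langle\xi,w\rangle$
does not depend on $w\in T_xY$.

Write $T_xY=\R^m\times C$, where the cone $C$ contains no line. Then $h$ is
the composition of a translation of $\R^m$ with an isometry $h'$ that fixes
$o$. We obtain $\langle\xi,h'w\rangle=\langle\xi,w\rangle$ for all $w$ and a
dense set of directions $\xi$. Hence $h'$ is the identity.

Thus $H$ consists of translations, and $T_zZ=(\R^m/H)\times C$. This space
is contractible, so $H$ is a linear subspace. By Lemma~\ref{lem:dim}, it has
dimension $l$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Fix $i$ for which Lemmas~\ref{lem:kernel} and~\ref{lem:maps} hold. The
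identity of $M_i$ factors up to homotopy through $W_i/\Gamma_i$. This space
is compact and locally contractible, of dimension $\rank A_i+\dim Z$. Since
$H^n(M_i;\Z_2)\ne0$, Lemmas~\ref{lem:kernel} and~\ref{lem:dim} give
\[
n\le\rank A_i+\dim Z\le(l-s)+(\dim Y-l)\le n-s .
\]
Hence $s=0$, $\dim Y=n$ and $\rank A_i=l$. In particular, $G_0$ is simply
connected and has no nontrivial compact subgroup, so it acts freely. Also
$l=n-\dim Z=k$. This proves (1), and it proves (3) for almost all $i$. Since
$\omega$ is arbitrary, (3) holds for all large $i$.

The principal bundle $Y\to Z$ has contractible structure group, so it is
trivial. Therefore
\[
Y\cong\R^k\times Z\cong W_i .
\]
By Theorem~\ref{thm:kapovitch}, $Y$ is a topological $n$-manifold. By
Theorem~A, it is simply connected.

The maps $u$ and $v$ of Lemma~\ref{lem:maps} are thus proper maps between
orientable $n$-manifolds, and $v\circ u$ is properly homotopic to the
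identity. So $u$ has degree $\pm1$. By Poincar\'e duality with compact
supports, $u$ is surjective on homology. Since $\widetilde M_i$ is
contractible, $W_i$ is acyclic. Hence $Y$ is contractible, and so is $Z$.

Finally, Lemma~\ref{lem:cone} shows that each space of directions of $Z$ is
an iterated space of directions of $Y$. By Theorem~\ref{thm:kapovitch}, it
is homeomorphic to a sphere; this use of Kapovitch's theorem follows
\cite{BNS}. By Perelman's theorem, $Z$ is a topological manifold. This
proves (2). If $\Lambda$ is torsion-free, then it acts freely on $Z$, and
$X=Z/\Lambda$ is a closed aspherical manifold.
\end{proof}

\end{document}
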